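# The sharp Payne–Pólya–Weinberger inequality for the Robin Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension and for every positive Robin parameter, the ball uniquely maximizes $\lambda_2/\lambda_1$ among bounded Lipschitz domains with prescribed $\lambda_1$. This extends the Ashbaugh–Benguria theorem to Robin boundary conditions and gives the optimal bound for $\lambda_2$ in terms of $\lambda_1$ and the parameter. The proof turns Bossel's level-set identity into a monotonicity formula that remains valid for level sets meeting the boundary.

## 1. Introduction

Let $N\ge2$, $\beta>0$, and let $\Omega\subset\mathbb R^N$ be a bounded connected Lipschitz domain. Write $0<\lambda_1(\Omega,\beta)<\lambda_2(\Omega,\beta)\le\cdots$ for the eigenvalues of
$$-\Delta u=\lambda u\ \text{ in }\Omega,\qquad \partial_\nu u+\beta u=0\ \text{ on }\partial\Omega .$$
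They satisfy $\lambda_k(s\Omega,\beta/s)=s^{-2}\lambda_k(\Omega,\beta)$. Put
$$\mathcal R(\alpha)=\frac{\lambda_2(B_1,\alpha)}{\lambda_1(B_1,\alpha)},$$
so that the eigenvalue ratio of a ball of radius $s$ is $\mathcal R(\beta s)$.

### Previous results

For Dirichlet conditions, Payne, Pólya and Weinberger conjectured that the ball maximizes $\lambda_2/\lambda_1$, and Ashbaugh and Benguria [2, 3] proved it. For Robin conditions, Payne and Schaefer [13] proved $\lambda_2/\lambda_1\le3$ in the plane for sufficiently large $\beta$, and asked for which parameters the disk is the maximizer. Henrot restated the question as [10, Open problem 15].

The Robin ratio is not scale invariant, so the question needs a normalization. Prescribing the volume does not work. Bucur gave a counterexample (see [11]), and Dai and Sun [7] showed that the ratio is unbounded on smooth connected domains of given volume, for every $\beta>0$.

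The best positive results I know of are due to Dai and Shi [6], as sharpened by Dai and Sun [7]. Let $u>0$ be the first eigenfunction of a $C^2$ domain, and define $\widetilde R$ by $|B_{\widetilde R}|=|\{u>\max_{\partial\Omega}u\}|$. Then
$$\lambda_2/\lambda_1\le\mathcal R(\tau),\qquad\text{where }\ \lambda_1(B_1,\tau)=\widetilde R^{\,2}\lambda_1(\Omega,\beta), \tag{1}$$
with $\tau=\infty$ if the last equation has no solution. This bound uses only the level sets that avoid $\partial\Omega$, and it depends on the unknown eigenfunction through $\widetilde R$.

Dai and Sun also proved [7, Theorem 1.3] that $\mathcal R$ is continuous and strictly decreasing, from $+\infty$ to the Dirichlet ratio $\mathcal R(\infty)$. We use this only in Corollary 2.

### New results

The function $s\mapsto\lambda_1(B_s,\beta)$ decreases continuously and strictly from $\infty$ to $0$. Hence there is a unique $\rho>0$ with
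$$\lambda_1(B_\rho,\beta)=\lambda_1(\Omega,\beta).$$

**Theorem 1.** *For every $N\geq2$, every $\beta>0$ and every bounded connected Lipschitz domain $\Omega\subset\mathbb R^N$,*
$$\lambda_2(\Omega,\beta)\le\lambda_2(B_\rho,\beta). \tag{2}$$
*More strongly,*
$$\sum_{i=1}^{N-1}\frac1{\lambda_{i+1}(\Omega,\beta)-\lambda_1(\Omega,\beta)}\ \ge\ \frac{N-1}{\lambda_2(B_\rho,\beta)-\lambda_1(B_\rho,\beta)}. \tag{3}$$
*Equality holds in either inequality if and only if $\Omega$ is a ball.*

Inequality (2) is (1) with $\widetilde R$ replaced by $\rho$. Thus (1) yields (2) only under the additional hypothesis $\widetilde R\ge\rho$, which fails on very simple domains. For example, on the rectangle $(-2,2)\times(-1,1)$, separation of variables gives $\widetilde R\to2^{1/4}$ and $\rho\to4/3$ as $\beta\to0$. Letting $\beta\to\infty$ in (2) recovers the Ashbaugh–Benguria inequality.

**Corollary 2.** *Fix $N\ge 2$ and $\beta>0$.*

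1. *Among convex domains of given inradius, the ball uniquely maximizes $\lambda_2/\lambda_1$.*
2. *A ball is determined among all bounded connected Lipschitz domains by its first two Robin eigenvalues.*
3. *Let $c>\mathcal R(\infty)$ and $\alpha_c=\mathcal R^{-1}(c)$. Then $\lambda_2\le c\lambda_1$ for every domain with $\beta^2/\lambda_1\ge\alpha_c^2/\lambda_1(B_1,\alpha_c)$. This threshold is optimal.*
4. *A pair $(x,y)$ equals $(\lambda_1,\lambda_2)$ for some bounded Lipschitz open set, possibly disconnected, if and only if $0<x\le y\le\lambda_2(B,\beta)$, where $B$ is the ball with $\lambda_1(B,\beta)=x$.*

The answer to the Payne–Schaefer question is therefore "for every $\beta>0$", among all domains when $\lambda_1$ is prescribed and among convex domains when the inradius is prescribed. Part 3 with $N=2$ and $c=3$ is a sharp form of their bound. Laugesen's separate conjecture for convex domains of prescribed volume [11, Conjecture G] is not settled here.

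### Method

The Robin Faber–Krahn inequalities of Bossel [4] and Daners [8], and the Gaussian version of Chiacchio and Gavitone [5], rest on one idea. One divides the equation by $u$, integrates over a superlevel set, and uses the isoperimetric inequality to compare with the increasing logarithmic derivative of the model ground state.

We use the same idea to control the distribution of $u$. Bossel's identity becomes a system of differential inequalities in the volume radius of the level sets (Lemma 6). The main new step is the construction of a weight (Lemmas 4 and 5) for which this system has a sharp monotonicity formula, (18) below. This formula replaces Chiti's comparison theorem in the Ashbaugh–Benguria argument.

The trial functions are those of [2, 3], and the summation leading to (3) is due to Wang and Xia [14]. For Dirichlet conditions, the version of (3) with $N$ terms was recently proved in [12].

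## 2. The comparison ball

By scaling, assume until the end of the proof of Theorem 1 that $\lambda_1(\Omega,\beta)=1$. Write
$$n=n(r)=\frac{N-1}{r},\qquad z(r)=r^{1-N/2}J_{N/2-1}(r),\qquad \psi=-\frac{z'}z .$$
Let $j_1<j_2<\cdots$ be the positive zeros of $z$. The product formula for Bessel functions gives, on $[0,j_1)$,
$$\psi(r)=\sum_{k\ge1}\frac{2r}{j_k^2-r^2}=\frac rN+\sum_{k\ge1}c_kr^{2k+1},\qquad c_k>0. \tag{4}$$
By the equation for $z$ and by (4),
$$\psi'=1+\psi^2-n\psi,\qquad \psi'\ge\psi/r>0. \tag{5}$$
The radius $\rho\in(0,j_1)$ is determined by $\psi(\rho)=\beta$.

Let $\gamma=\lambda_2(B_\rho,\beta)-1$. It is standard (see [9] or [7, Proposition A.1]) that $\lambda_2(B_\rho,\beta)$ has the $N$ eigenfunctions $z_1(|x|)x_i/|x|$, where
$$z_1(r)=r^{1-N/2}J_{N/2}\big(\sqrt{1+\gamma}\,r\big)>0\quad\text{on }(0,\rho].$$
Set
$$g=\frac{z_1}{z},\qquad \omega=r^{N-1}z^2,\qquad \kappa=\gamma-\frac{N-1}{r^2}.$$
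Then $g$ is analytic on $[0,\rho]$, with $g(0)=0$ and $g'(0)>0$. Since $z$ and $z_1$ satisfy the same Robin condition,
$$(\omega g')'=-\kappa\omega g,\qquad g'(\rho)=0. \tag{6}$$
Extend $g$ by the constant $g(\rho)$ for $r\geq\rho$, and define on $(0,\infty)$
$$W=g'^2-\kappa g^2=g'^2+(N-1)\frac{g^2}{r^2}-\gamma g^2 .$$

The next lemma is known; it is the Riccati argument of [3], adapted in [6, 7]. We include the proof.

**Lemma 3.** *The function $\kappa$ vanishes at some $r_0\in(0,\rho)$, and $g'>0$ on $(0,\rho)$. The function $g$ is concave on $[0,\infty)$, so $0\le g'\le g/r$. The function $W$ is bounded and nonincreasing, and $W<0$ on $[\rho,\infty)$.*

*Proof.* The function $\omega g'$ vanishes at $0$ and $\rho$, and $\kappa$ is strictly increasing. By (6), $\kappa$ changes sign in $(0,\rho)$, and $\omega g'$ first increases and then decreases. So $g'>0$ on $(0,\rho)$.

The function $q=rg'/g$ satisfies $q(0)=1$, $q(\rho)=0$ and $rq'=T(r,q)$, where
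$$T(r,c)=(1-c)(N-1+c)+2c\,r\psi(r)-\gamma r^2 .$$
For $c>0$, this is a convex function of $r^2$, by (4).

Suppose $q'(r_2)>0$ for some $r_2\in(0,\rho)$. Put $c=q(r_2)>0$, so that $T(r_2,c)>0$. At the first $r_3>r_2$ with $q(r_3)=c$ we have $T(r_3,c)\le0$. There is also $r_1\in[0,r_2)$ with $T(r_1,c)\le0$: take $r_1=0$ if $c\ge1$, and the first point where $q=c$ otherwise. This contradicts convexity.

Hence $q'\le0$ and $0\le q\le1$, so $r^2g''/g=rq'+q^2-q\le0$. Each of $g'^2$, $g^2/r^2$ and $-g^2$ is therefore bounded and nonincreasing. Finally, $W=-\kappa g(\rho)^2<0$ for $r\ge\rho$. ∎

## 3. Construction of the weight

Define
$$\eta=\beta-\psi\ \text{ on }[0,\rho],\qquad A=1+\beta^2-n\beta\ \text{ on }(0,\infty).$$
The function $A$ is increasing, and $A(\rho)=\psi'(\rho)\ge\beta/\rho$ by (5). Hence
$$A(r)\ge\beta/r\qquad(r\ge\rho). \tag{7}$$

**Lemma 4.**

(a) *On $(0,\rho)$ we have $\ \dfrac{g''}{g'}\ge-\dfrac{\psi'}{\eta}-\eta-\dfrac1r$.*

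(b) *The function $r^2\kappa/A$ is increasing on $[\rho,\infty)$.*

*Proof.* **Step 1: a concave auxiliary function.** Let
$$F(r)=\begin{cases}A/r+\eta/r^2,&0<r\le\rho,\\ \rho A/r^2,&r\ge\rho.\end{cases}$$
Since $\eta(\rho)=0$ and $\eta'(\rho)=-A(\rho)$, both expressions have value $A/\rho$ and derivative $A'/\rho-2A/\rho^2$ at $r=\rho$. Thus $F$ is $C^1$.

Write $F(r)=\widehat F(v)$ with $v=r^{-2}$. By (4),
$$\widehat F(v)=\begin{cases}\left(1+\beta^2-\frac1N\right)v^{1/2}-(N-2)\beta v-\sum_{k\ge1}c_kv^{1/2-k},&v\ge\rho^{-2},\\[2pt] \rho(1+\beta^2)v-\rho(N-1)\beta v^{3/2},&v\le\rho^{-2}.\end{cases}$$
Every term is concave, so $\widehat F$ is concave on $(0,\infty)$. It is positive on $(0,\rho^{-2}]$ by (7).

On $(0,\rho]$ put
$$E(r)=\exp\Big(-\int_0^r\eta\Big),\qquad \Theta=\frac{\omega\eta E}{r}.$$
We have $\omega'/\omega=n-2\psi$, and (5) gives $\psi'+\eta^2+(2\psi-n)\eta=A$. Therefore
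$$\Theta'=-\omega EF. \tag{8}$$
Also $\Theta(\rho)=0$, and $\Theta(0+)=0$ when $N\ge3$. Note that $g/E$ is positive and strictly increasing on $(0,\rho]$.

**Step 2: $F(r_0)>0$.** Put $v_0=r_0^{-2}$, so that $\kappa=(N-1)(v_0-v)$.

If $N=2$, then $rF=1+\beta^2-\psi/r$ is decreasing on $(0,\rho]$ and positive at $\rho$. So $F>0$ everywhere.

If $N\ge3$, let $\langle\cdot\rangle$ denote the average over $(0,\rho)$ with respect to $\omega E\,dr$. The function $v=r^{-2}$ is integrable for this measure. Integrating (8) and (6) gives
$$\langle F\rangle=0,\qquad\langle\kappa g/E\rangle=0.$$
Since $\kappa\cdot\big(g/E-(g/E)(r_0)\big)>0$ for $r\ne r_0$, we get $\langle\kappa\rangle<0$, that is, $\langle v\rangle>v_0$. Jensen's inequality gives $\widehat F(\langle v\rangle)\ge\langle F\rangle=0$. As $\rho^{-2}<v_0<\langle v\rangle$ and $\widehat F(\rho^{-2})>0$, concavity gives $\widehat F(v_0)>0$.

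**Step 3: proof of (b).** By concavity and Step 2, $F>0$ on $[r_0,\infty)$. Moreover, $\{F<0\}$ is either empty or an interval $(0,r_-)$ with $r_-<r_0$. Wherever $\widehat F\ne0$, concavity also gives
$$\frac{d}{dv}\,\frac{v_0-v}{\widehat F(v)}=-\frac{\widehat F(v)+(v_0-v)\widehat F'(v)}{\widehat F(v)^2}\le-\frac{\widehat F(v_0)}{\widehat F(v)^2}<0 .$$
Thus $\kappa/F$ is positive and increasing in $r$, both on $(r_0,\infty)$ and on $\{F<0\}$. This proves (b).

**Step 4: proof of (a).** Assertion (a) says that $(\omega g')'/(\omega g')\ge\Theta'/\Theta$. By (6) and (8), this is equivalent to
$$\kappa g\,\Theta\le EF\,\omega g'. \tag{9}$$
If $\kappa(r)\le0\le F(r)$, then (9) is clear.

Otherwise $r$ lies in $(r_0,\rho)$ or in $\{F<0\}$. On each of these intervals the function $\chi=(\kappa/F)(g/E)$ is positive and increasing, and $(\omega g')'=\chi\Theta'$.

If $r\in(r_0,\rho)$, then $\Theta'<0$ on $(r,\rho)$, so
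$$(\omega g')(r)=\int_r^\rho\chi\,(-\Theta')\ge\chi(r)\Theta(r).$$
Multiplying by $EF>0$ gives (9).

If $F(r)<0$, then $N\ge3$ and $\Theta'>0$ on $(0,r)$, so
$$(\omega g')(r)=\int_0^r\chi\,\Theta'\le\chi(r)\Theta(r).$$
Multiplying by $EF<0$ gives (9). ∎

Now define the weight $m$ and a barrier $b$ by
$$m=\frac{gg'}{\psi\eta},\quad b=\psi\quad\text{on }(0,\rho);\qquad\quad m=\frac{g(\rho)^2\kappa}{\beta A},\quad b=\beta\quad\text{on }[\rho,\infty).$$
Both $gg'$ and $\psi\eta$ have simple zeros at $0$ and $\rho$. Since $g''(\rho-)=-\kappa(\rho)g(\rho)$ and $\eta'(\rho)=-A(\rho)$, the two formulas for $m$ agree at $\rho$. So $m$ is positive, continuous and piecewise $C^1$ on $[0,\infty)$.

For $r\ne\rho$ put
$$Q(r,p)=m'\,p(\beta-p)+m\big[\beta-2p+(n-\beta)p^2\big].$$

**Lemma 5.** *For $r\neq\rho$ and $0\le p\le b(r)$, we have $Q(r,p)\ge W(r)$.*

*Proof.* First, $Q(r,b)=W$. For $r>\rho$ this reads $-\beta mA=-\kappa g(\rho)^2$, which is the definition of $m$. For $r<\rho$, (6) gives $W=(gg')'+(n-2\psi)gg'$. Substituting $gg'=m\psi\eta$ and using (5),
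$$W=m'\psi\eta+m\big[(\beta-2\psi)(1+\psi^2-n\psi)+(n-2\psi)\psi\eta\big]=Q(r,\psi).$$

Next, with $\ell=m'/m$,
$$Q(r,p)-Q(r,b)=m\,(b-p)\,L(p),\qquad L(p)=2+(\beta-n)(p+b)+(p+b-\beta)\ell .$$
Since $L$ is affine, it suffices to show that $L(0)\ge0$ and $L(b)\ge0$.

*Case $r>\rho$.* Lemma 4(b) gives $\ell\ge-2/r$. By (7),
$$L(0)=1+A>0,\qquad L(\beta)=2A+\beta\ell\ge0 .$$

*Case $r<\rho$.* Here
$$\ell=\frac{g'}g+\frac{g''}{g'}-\frac{\psi'}\psi+\frac{\psi'}\eta .$$
We know that $0\le g'/g\le1/r\le\psi'/\psi$ and $g''\le0$. Together with Lemma 4(a), this gives
$$-\frac{2\psi'}\psi-\eta\ \le\ \ell\ \le\ \frac{\psi'}\eta. \tag{10}$$
By (5), $1+(\beta-n)\psi=\psi'+\psi\eta$. Hence
$$L(0)=1+\psi'+\psi\eta-\eta\ell,\qquad L(\psi)=2\psi'+2\psi\eta+(\psi-\eta)\ell .$$
The upper bound in (10) gives $L(0)>0$. If $\psi\le\eta$, it also gives $(\psi-\eta)\ell\ge-\psi'$. If $\psi>\eta$, the lower bound gives $(\psi-\eta)\ell\ge-2\psi'-\psi\eta$. In both cases $L(\psi)>0$. ∎

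## 4. The level sets of the ground state

Let $u>0$ be the first eigenfunction of $\Omega$, and let $\mathcal H$ denote $(N-1)$-dimensional Hausdorff measure. Thus
$$\int_\Omega\nabla u\cdot\nabla\zeta+\beta\int_{\partial\Omega}u\zeta\,d\mathcal H=\int_\Omega u\zeta\qquad(\zeta\in H^1(\Omega)). \tag{11}$$
On a bounded connected Lipschitz domain, the first Robin eigenfunction is continuous and strictly positive on $\overline\Omega$; see [1]. Let $t_-$ and $t_+$ be its minimum and maximum. Since $u$ is real analytic and nonconstant in $\Omega$, we have $\nabla u\ne0$ almost everywhere.

Define $R$ by $|B_R|=|\Omega|$, and put $S(r)=\mathcal H(\partial B_r)$ and $U_t=\{x\in\Omega:u(x)>t\}$. Let $w:[0,R]\to[t_-,t_+]$ be the profile of the symmetric decreasing rearrangement of $u$, so that $|U_{w(r)}|=|B_r|$. Define
$$p(r)=\frac1{S(r)}\int_{U_{w(r)}}\Big(1+\frac{|\nabla u|^2}{u^2}\Big)dx,\qquad 0<r\le R .$$
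When $\Omega=B_\rho$, one has $p=\psi$.

**Lemma 6.** *The functions $w$ and $p$ are locally absolutely continuous on $(0,R]$, and*
$$p(0+)=0,\qquad p(R)=\beta\,\frac{\mathcal H(\partial\Omega)}{S(R)}\ge\beta. \tag{12}$$
*For almost every $r$ we have $\sigma:=-w'/w>0$, and there is $\xi=\xi(r)>0$ such that*
$$p'=1+\xi^2-np,\qquad p\ge\frac{\xi^2}\sigma+\beta\Big(1-\frac\xi\sigma\Big)_+. \tag{13}$$

*Proof.* Let $\Sigma_t=\{x\in\Omega:u(x)=t\}$, and put
$$a(t)=\int_{\Sigma_t}\frac{d\mathcal H}{|\nabla u|},\qquad e(t)=\int_{\Sigma_t}|\nabla u|\,d\mathcal H,\qquad P(t)=\mathcal H\big(\partial\Omega\cap\{u>t\}\big).$$
Since $\nabla u\neq0$ almost everywhere, the coarea formula gives
$$|U_t|=\int_t^{t_+}a(s)\,ds,\qquad \Gamma(t):=\int_{U_t}\Big(1+\frac{|\nabla u|^2}{u^2}\Big)=\int_t^{t_+}\Big(a(s)+\frac{e(s)}{s^2}\Big)ds .$$
By connectedness and Sard's theorem, $\Sigma_t$ is a nonempty smooth hypersurface for almost every $t\in(t_-,t_+)$. Hence $0<a,e<\infty$ almost everywhere.

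So $t\mapsto|U_t|$ is absolutely continuous with almost everywhere negative derivative, and its inverse is absolutely continuous too. It follows that $w$ and $\Gamma\circ w$ are absolutely continuous, and that null sets in $r$ correspond to null sets in $t=w(r)$.

Set $\xi=t^{-1}\sqrt{e/a}$. The chain rule gives, almost everywhere,
$$\sigma=\frac{S}{ta},\qquad (Sp)'=S(1+\xi^2).$$
This proves the equation in (13). Also, using Cauchy–Schwarz for the second relation,
$$\frac et=S\,\frac{\xi^2}\sigma,\qquad \mathcal H(\Sigma_t)\le\sqrt{ae}=S\,\frac\xi\sigma. \tag{14}$$

Take $\varphi\in C_c(0,\infty)$, let $\Phi(s)=\int_0^s\varphi$, and use $\zeta=\Phi(u)/u$ in (11):
$$\int_\Omega\varphi(u)\frac{|\nabla u|^2}u+\beta\int_{\partial\Omega}\Phi(u)\,d\mathcal H=\int_\Omega\Phi(u)\Big(1+\frac{|\nabla u|^2}{u^2}\Big).$$
Since $\varphi$ is arbitrary, the coarea formula and Fubini's theorem give Bossel's identity
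$$\Gamma(t)=\frac{e(t)}t+\beta P(t)\qquad\text{for a.e. }t. \tag{15}$$

We have $\partial U_t\subset\Sigma_t\cup(\partial\Omega\cap\{u\ge t\})$, and $\mathcal H(\partial\Omega\cap\{u=t\})=0$ for all but countably many $t$. The isoperimetric inequality therefore gives $S\le\mathcal H(\Sigma_t)+P(t)$ almost everywhere. By (14), $P\ge S(1-\xi/\sigma)_+$. Inserting this in (15) proves the inequality in (13).

Taking $\zeta=1/u$ in (11) gives $\Gamma(t_-)=\beta\mathcal H(\partial\Omega)$. With the isoperimetric inequality, this proves the assertion about $p(R)$. Taking $\zeta=(1-t/u)_+$ gives
$$t\int_{U_t}\frac{|\nabla u|^2}{u^2}\le\int_{U_t}(u-t).$$
Hence $t\,\Gamma(t)\le t_+|U_t|$, and so $p(r)\le t_+r/(Nt_-)$. ∎

**Proposition 7.** *For every $x_0\in\mathbb R^N$,*
$$\int_\Omega W(|x-x_0|)\,u^2\,dx\le0,$$
*and the inequality is strict unless $\Omega$ is a ball.*

*Proof.* By (12) there is a first $r_*\in(0,R]$ with $p(r_*)=\beta$. We claim that, almost everywhere on $(0,r_*)$,
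$$\xi\le p,\qquad \sigma(\beta-p)\le\xi(\beta-\xi). \tag{16}$$
The second inequality follows from (13), which gives $p\sigma\ge\xi^2+\beta(\sigma-\xi)$. For the first, if $\xi\ge\sigma$, then $p\ge\xi^2/\sigma\ge\xi$. If $\xi<\sigma$, then (13) bounds $p$ below by a convex combination of $\xi$ and $\beta$. Since $p<\beta$, this forces $\xi\le p$.

By (5), (13) and (16), the function $y=r^{N-1}(p-\psi)$ satisfies $y'\le(p+\psi)y$ on $(0,\min\{r_*,\rho\})$, and $y(0+)=0$. Gronwall's inequality gives $p\le\psi$ on this interval. Since $\psi<\beta$ on $(0,\rho)$, we conclude that
$$r_*\ge\rho,\qquad 0<p\le b\ \text{ on }(0,r_*]. \tag{17}$$

Consider the locally absolutely continuous function
$$M(r)=r^{N-1}\,w^2\,m\,p\,(\beta-p),$$
which satisfies $M(0+)=M(r_*)=0$. By (13) and (16), almost everywhere on $(0,r_*)$,
$$\begin{aligned}
\frac{M'}{r^{N-1}w^2}
&=(m'+nm-2\sigma m)\,p(\beta-p)+m(\beta-2p)(1+\xi^2-np)\\
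&\ge m'p(\beta-p)+m\big[\beta-2p+np^2+(\beta-2p)\xi^2-2p\xi(\beta-\xi)\big]\\
&=Q(r,p)+\beta m(\xi-p)^2 .
\end{aligned}$$
By (17) and Lemma 5 we obtain the monotonicity formula
$$M'\ge W\,w^2\,r^{N-1}\qquad\text{a.e. on }(0,r_*). \tag{18}$$
Integrating gives $\int_0^{r_*}Ww^2r^{N-1}dr\le0$.

Since $W$ is bounded and nonincreasing, the Hardy–Littlewood inequality, applied to $W-\inf W$ and $u^2\mathbf 1_\Omega$, yields
$$\int_\Omega W(|x-x_0|)u^2\,dx\le\int_0^RWw^2S\,dr\le\int_{r_*}^RWw^2S\,dr .$$
Because $r_*\ge\rho$, the last integrand is negative. So the last integral is nonpositive, and it vanishes only if $r_*=R$. In that case (12) gives $\mathcal H(\partial\Omega)=S(R)$, and $\Omega$ is a ball by the equality case of the isoperimetric inequality. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

Let $G(r)=\int_0^rg$. The function $x_0\mapsto\int_\Omega G(|x-x_0|)u^2dx$ is $C^1$ and coercive. Place the origin at a minimum point. Writing $r=|x|$, $\theta=x/r$ and $f_i=g(r)\theta_i$, we then have
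$$\int_\Omega f_iu^2=0\qquad(i=1,\dots,N).$$

Let $u_1=u,u_2,\dots$ be orthogonal eigenfunctions. Apply the QR factorization to the $N\times(N-1)$ matrix $\big(\int_\Omega f_iu\,u_{j+1}\big)_{i,j}$. After an orthogonal change of coordinates, $f_iu$ is orthogonal to $u_1,\dots,u_i$ for each $i=1,\dots,N$.

Each $f_i$ is Lipschitz, and (11) with $\zeta=f_i^2u$ gives
$$\int_\Omega|\nabla(f_iu)|^2+\beta\int_{\partial\Omega}(f_iu)^2d\mathcal H-\int_\Omega(f_iu)^2=\int_\Omega|\nabla f_i|^2u^2 .$$
With $\gamma_i=\lambda_{i+1}(\Omega,\beta)-1>0$, the variational principle therefore gives
$$\int_\Omega g^2\theta_i^2u^2\le\frac1{\gamma_i}\int_\Omega\Big[\frac{g^2}{r^2}-\Big(\frac{g^2}{r^2}-g'^2\Big)\theta_i^2\Big]u^2. \tag{19}$$

Put $h=\frac1{N-1}\sum_{i=1}^{N-1}\gamma_i^{-1}$. We have $g^2/r^2\ge g'^2$, $\ \sum_{i=1}^N\theta_i^2/\gamma_i\ge1/\gamma_N$, and $1/\gamma_N\le h$. Summing (19) over $i=1,\dots,N$ gives
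$$\int_\Omega g^2u^2\le\int_\Omega\Big[(N-1)h\,\frac{g^2}{r^2}+\frac{g'^2}{\gamma_N}\Big]u^2\le h\gamma\int_\Omega g^2u^2+h\int_\Omega Wu^2 .$$
By Proposition 7, $h\gamma\ge1$, with strict inequality unless $\Omega$ is a ball. This is (3). Since $h\le1/\gamma_1$, inequality (2) follows, again strictly unless $\Omega$ is a ball.

If $\Omega$ is a ball, its radius is $\rho$ and $\gamma_1=\dots=\gamma_N=\gamma$. So equality holds in both inequalities. ∎

### Proof of Corollary 2

We drop the normalization $\lambda_1=1$. Theorem 1 says that $\lambda_2/\lambda_1\le\mathcal R(\beta\rho)$, with equality only for balls.

**1.** Let $\Omega$ be convex with inradius $s$, positioned so that $B_s\subset\Omega$. We first check the known inequality $\lambda_1(\Omega,\beta)\le\lambda_1(B_s,\beta)$.

Convexity gives $d(y):=y\cdot\nu(y)\ge s$ almost everywhere on $\partial\Omega$. Let $\phi(|x|/s)$ be the ground state of $B_s$. Use the trial function that equals $\phi(\tau)$ at $x=\tau y$, for $y\in\partial\Omega$ and $0\le\tau\le1$. Here $dx=\tau^{N-1}d(y)\,d\tau\,d\mathcal H(y)$ and $|\nabla\tau|=1/d(y)$. With $I_0=\int_0^1\phi^2\tau^{N-1}d\tau$ and $I_1=\int_0^1\phi'^2\tau^{N-1}d\tau$,
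$$\lambda_1(\Omega,\beta)\le\frac{\int_{\partial\Omega}\big(I_1/d(y)+\beta\phi(1)^2\big)\,d\mathcal H}{I_0\int_{\partial\Omega}d(y)\,d\mathcal H}\le\frac{I_1/s+\beta\phi(1)^2}{sI_0}=\lambda_1(B_s,\beta).$$
Thus $\rho\ge s$. Since $\mathcal R$ is decreasing, $\lambda_2/\lambda_1\le\mathcal R(\beta\rho)\le\mathcal R(\beta s)$, with equality only for the ball.

**2.** This is the equality case of (2).

**3.** With $k=\sqrt{\lambda_1}$, the boundary condition on $B_\rho$ reads $\beta/k=\psi(k\rho)$, so $\beta\rho=k\rho\,\psi(k\rho)$. Hence $\beta\rho$ is a strictly increasing function of $\beta^2/\lambda_1$, and the stated condition is equivalent to $\beta\rho\ge\alpha_c$. It therefore implies $\lambda_2/\lambda_1\le c$. Balls with $\beta\rho<\alpha_c$ have ratio greater than $c$, so the threshold is optimal.

**4.** For necessity, apply (2) to a component with the smallest first eigenvalue. The second eigenvalue of the whole set is at most that of this component. For sufficiency, take the disjoint union of $B$ and a ball whose first eigenvalue is $y$. ∎
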